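\documentclass[a4paper,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\re}{\operatorname{Re}}
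\newcommand{\dd}{\mathrm d}

\title[Universal bounds for operator product coefficients]
{Universal bounds for operator product coefficients in conformal field theories of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a unitary conformal field theory in spacetime dimension $d\ge3$ whose fields are associated with a local net of von Neumann algebras. We prove that the operator product coefficients of normalized scalar primaries of scaling dimensions $h_i$ satisfy $|C_{ijk}|\le A^{h_i+h_j+h_k}$, where $A$ depends on $d$ alone. Analogous bounds hold for fields of any spin, and the central charge is bounded away from zero. These results follow from a hypercontractive inequality for dilations which holds, with the same constants, in every such theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

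\subsection{Main results}\label{ssec:results}

Let $d\ge3$, and let $\cA$ be a conformal net in spacetime dimension $d$, with Hilbert space $\cH$, vacuum vector $\Omega$ and vacuum state $\omega$ (Definition~\ref{def:net}). Let $(\phi_i)$ be an orthonormal family of scalar primary fields associated with $\cA$, of scaling dimensions $h_i$ (Section~\ref{ssec:fields}). Their operator product coefficients $C_{ijk}$ are defined by
\[
 \langle\Omega,\phi_i(x_1)\phi_j(x_2)\phi_k(x_3)\Omega\rangle
 =\frac{C_{ijk}}{|x_{12}|^{h_i+h_j-h_k}\,|x_{23}|^{h_j+h_k-h_i}\,|x_{13}|^{h_i+h_k-h_j}},
\]
where $x_1,x_2,x_3$ are distinct points at time zero and $x_{ab}=x_a-x_b$. If the theory has a stress tensor, its \emph{central charge} $C_T>0$ is the coefficient of the two-point function of that tensor.

A basic question of the conformal bootstrap is whether $C_{ijk}$ can be bounded in terms of the three scaling dimensions, independently of the theory.

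\begin{maintheorem}\label{thm:OPE}
For each $d\ge3$ there is a constant $A<\infty$ such that the following hold for every conformal net in dimension $d$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every orthonormal family of scalar primaries associated with the net, and for all $i$ and $j$,
\[
 \sum_k|C_{ijk}|^2A^{-2h_k}\le A^{2(h_i+h_j)}.
\]
In particular, $|C_{ijk}|\le A^{h_i+h_j+h_k}$.
\item If a nonzero stress tensor is associated with the net, then $C_T\ge1/A$.
\end{enumerate}
\end{maintheorem}

No assumption is made on the spectrum of scaling dimensions or on its multiplicities, and part~(i) does not require a stress tensor. Proposition~\ref{prop:points} gives the corresponding bound for any number of fields of any spin. Exponential growth in (i) cannot be avoided, and (i) fails for $d=2$ (Remark~\ref{rem:sharp}). We make no attempt to find the best value of $A$.

Theorem~\ref{thm:OPE} is a consequence of an inequality for bounded observables. For a ball $B$ in the time-zero hyperplane $\R^{d-1}$, let $\cA(B)$ be the algebra of the double cone with base $B$, let $\Delta_B$ be its modular operator with respect to $\Omega$, and put
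\[
 \|a\|_{2,B}=\|\Delta_B^{1/4}a\Omega\|\qquad(a\in\cA(B)).
\]
This is the norm of the state that $a$ defines in radial quantization. We write $\varepsilon B$ for the ball with the same centre as $B$ and $\varepsilon$ times its radius.

\begin{maintheorem}\label{thm:multilinear}
For each $d\ge3$ there is a constant $\gamma>0$ with the following property. Let $\cA$ be a conformal net in dimension $d$, let $B_1,\dots,B_N\subset\R^{d-1}$ be pairwise disjoint balls, $N\ge2$, and put $\varepsilon=N^{-\gamma}$. Then
\[
 |\omega(a_1\cdots a_N)|\le\prod_{i=1}^N\|a_i\|_{2,\varepsilon B_i}
 \qquad\bigl(a_i\in\cA(\varepsilon B_i)\bigr).
\]
\end{maintheorem}

In the language of Segal's axioms \cite{Seg04}, the amplitude of a sphere with $N$ sufficiently small holes, centred on an equator, is a multilinear contraction on $\cH$.

Caracciolo--Rychkov obtained theory-independent upper bounds on operator product coefficients in $d=4$, for a bounded range of scaling dimensions, by a numerical study of one crossing equation \cite{CR10}. Numerical lower bounds for $C_T$ in $d=3$ were found in \cite{DKKPS18}. Among analytic results, \cite{PRER12} determines the decay of the tail of the operator product expansion in a given four-point function, and \cite{PZ21} bounds the values of correlators under assumptions on the gap in the spectrum. To our knowledge, no theory-independent bound valid for all scaling dimensions was known when $d\ge3$. For chiral theories on the circle, genus zero sewing operators are constructed from conformal nets in \cite{HT26}, and their boundedness for unitary vertex operator algebras is studied in \cite{VOA26}.

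The existence of the net is a real hypothesis. Our proof takes logarithms of local operators, and it does not derive Theorem~\ref{thm:OPE} from the crossing equations alone. See \cite{KQR21} for the relations between the Euclidean bootstrap axioms and other axiom systems.

We deduce Theorem~\ref{thm:multilinear} from an analogue of Nelson's hypercontractive inequality for the free field \cite{Nel73}. Let $M$ be the algebra of the unit ball, and let $T_t:M\to M$, $t\ge0$, be the endomorphism induced by the dilation $x\mapsto e^{-t}x$. Let $\|\cdot\|_{p,B}$ be the noncommutative $L^p$ norms of $(\cA(B),\omega)$ recalled in Section~\ref{ssec:Lp}. For the unit ball we omit $B$.

\begin{maintheorem}\label{thm:hyper}
For each $d\ge3$ there is a constant $\gamma>0$ such that, for every conformal net in dimension $d$,
\[
 \|T_ta\|_q\le\|a\|_2\qquad(a\in M,\ \ 2\le q<\infty,\ \ t\ge\gamma\log q).
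\]
\end{maintheorem}

\begin{proof}[Proof of Theorem~\ref{thm:multilinear} (assuming Theorem~\ref{thm:hyper})]
Let $a_i\in\cA(B_i)$. By locality, $\prod_{i\ne j}a_i$ belongs to the commutant of $\cA(B_j)$. The definition \eqref{eq:L1} of the $L^1$ norm therefore gives
\[
 |\omega(a_1\cdots a_N)|\le\|a_j\|_{1,B_j}\prod_{i\ne j}\|a_i\|\qquad(1\le j\le N).
\]
By multilinear interpolation, the points $(1/p_1,\dots,1/p_N)$ for which this form is contractive on the product of the spaces $L^{p_i}$ form a convex set. That set contains the standard basis vectors, and hence their barycentre. Thus $|\omega(a_1\cdots a_N)|\le\prod_i\|a_i\|_{N,B_i}$. A translation and a dilation carry $B_i$ to the unit ball, so Theorem~\ref{thm:hyper} with $q=N$ gives $\|a_i\|_{N,B_i}\le\|a_i\|_{2,\varepsilon B_i}$ whenever $a_i\in\cA(\varepsilon B_i)$.
\end{proof}

\subsection{Method and organization}\label{ssec:method}

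Let $H$ be the conformal Hamiltonian. Most of the work goes into the estimate
\begin{equation}\label{eq:intro-Holder}
 \|ae^{-2H}\|\le\|a\|^{1-\theta}\|a\Omega\|^\theta\qquad(a\in M),
\end{equation}
where $\theta>0$ depends only on $d$. The Reeh--Schlieder theorem says that a local operator which annihilates the vacuum is zero, and \eqref{eq:intro-Holder} makes this quantitative. A related inequality, which bounds the response of a local detector by its dark count rate and a state-dependent approximation error, is studied in \cite{FC26}.

To prove \eqref{eq:intro-Holder}, we follow the expectation of a local observable in a state of finite energy while the observable is contracted to a point, where it tends to its vacuum value. If the expectation changes quickly under a conformal transformation, a local unitary lowers the mean of some positive generator. Such gains add up over disjoint balls, and their sum cannot exceed the mean that was initially available. This is a quantitative use of passivity in the sense of Pusz--Woronowicz \cite{PW78}; the idea of combining positivity of the energy with many commuting translates is due to Buchholz \cite{Buc90}. The sphere $S^{d-1}$ holds about $r^{-(d-1)}$ disjoint balls of radius $r$, while the generators act on each ball with strength $r^{-1}$. The resulting factor $r^{d-2}$ makes the total change summable over scales precisely when $d\ge3$.

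The observable has to be chosen with care. For an effect of vacuum probability $e^{-s}$, we use the logarithm of a smoothed version of that effect. The logarithm has size $s$, so the obvious bound for its double commutator with a generator is of order $s^2$. The smoothing improves this to order $s$, and that gain is responsible for the power law in \eqref{eq:intro-Holder}.

Section~\ref{sec:conventions} lists the axioms and the results we quote. Section~\ref{sec:slow} proves the commutator estimate and constructs the smoothing. Section~\ref{sec:energy} carries out the summation over scales. Section~\ref{sec:Holder} passes from expectation values to \eqref{eq:intro-Holder} by means of a time-dependent exponential weight, adapting the arguments of Gross \cite{Gro75} and Davies \cite{Dav87}. Theorem~\ref{thm:hyper} is proved in Section~\ref{sec:hyper}, and Theorem~\ref{thm:OPE} in Section~\ref{sec:OPE}.

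\section{Notation and conventions}\label{sec:conventions}

Throughout, $d\ge3$ and $n=d-1$. The letters $c$ and $C$ denote positive constants which depend only on $d$ and may change from line to line. In particular, they never depend on the net. Inner products are linear in the second variable. For a unit vector $\psi$ we write $\psi(a)=\langle\psi,a\psi\rangle$, and $\psi(Q)=\|Q^{1/2}\psi\|^2\in[0,\infty]$ when $Q$ is a positive self-adjoint operator. Operator-valued integrals are weak integrals.

\subsection{The conformal group}\label{ssec:group}

Let $\Gamma$ be the universal cover of $SO_0(d,2)$, acting on the Einstein cylinder $\R\times S^n$, and let $\fg$ be its Lie algebra. Embed Minkowski space in the cylinder in the usual way, so that its time-zero hyperplane is identified with $S^n$ minus a point by stereographic projection. Let $K\subset\Gamma$ be the compact connected subgroup covering the rotation group of $S^n$, and let $X_0\in\fg$ generate the time translations of the cylinder.

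Write $\Lambda_t=\exp(tD)$ for the dilation $x\mapsto e^{-t}x$. The operator $\operatorname{ad}D$ is diagonalizable with eigenvalues $0,\pm1$, so
\begin{equation}\label{eq:Ad}
 \|\Ad((k\Lambda_t)^{-1})\|\le Ce^t\qquad(k\in K,\ t\ge0)
\end{equation}
for any fixed norm on $\fg$. Put $O_t=\{|x^0|+|\mathbf x|<e^{-t}\}$. A \emph{diamond} is a set $gO_0$ with $g\in\Gamma$. Diamonds whose bases are disjoint round balls in $\{0\}\times S^n$ are spacelike separated.

Since $\fg$ is simple, it is spanned by the adjoint orbit of $X_0$. Fix a basis $X_1,\dots,X_m$ of $\fg$ contained in this orbit, and give $\fg$ the inner product for which the basis is orthonormal. Let $|g|$ be the distance from $g$ to the identity in the corresponding right-invariant Riemannian metric. Fix $\rho\in(0,1/2)$ so small that
\begin{itemize}
\item $\exp(\tau X_0)O_0\subset O_{-1}$ for $|\tau|\le\rho$, and $gO_{-1}\subset O_{-2}$ for $|g|\le\rho$;
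\item every $g$ with $|g|\le\rho$ equals $\exp(\tau_1X_1)\cdots\exp(\tau_mX_m)$ with $|\tau_i|\le C|g|$.
\end{itemize}

\subsection{Conformal nets}\label{ssec:nets}

\begin{definition}\label{def:net}
A \emph{conformal net} assigns to each diamond $O$ a von Neumann algebra $\cA(O)$ on a Hilbert space $\cH$, subject to the following conditions.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The assignment preserves inclusions, and the algebras of spacelike separated diamonds commute.
\item There is a strongly continuous unitary representation $U$ of $\Gamma$ such that $\alpha_g=\Ad U(g)$ maps $\cA(O)$ onto $\cA(gO)$.
\item If $U(\exp\tau X_0)=e^{i\tau H}$, then $H\ge0$ and $\ker H=\C\Omega$, where $\Omega$ is a $U$-invariant unit vector, cyclic for every $\cA(O)$.
\end{enumerate}
\end{definition}

Every finite tensor power of a conformal net is a conformal net. Put $M=\cA(O_0)$ and $T_t=\alpha_{\Lambda_t}$. By (a) and (c), $\Omega$ is cyclic and separating for $M$. Let $\Delta$ and $J$ be the modular operator and conjugation.

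We quote two results. First, $\Delta^{i\tau}$ is the image under $U$ of the standard one-parameter group of conformal transformations preserving $O_0$ \cite{BGL93}. Second, in a positive energy representation of the universal cover of $SL(2,\R)$, conjugation by the fourth root of the modular operator of an interval turns the dilations about its centre into the semigroup generated by the conformal Hamiltonian \cite[Section~3]{BDL07}. For the subgroup of $\Gamma$ acting on the time axis, these results give
\begin{equation}\label{eq:BDL}
 \Delta^{1/4}T_t(a)\Omega=e^{-tH}\Delta^{1/4}a\Omega\qquad(a\in M,\ t\ge0).
\end{equation}

Define $Q_i$ by $U(\exp\tau X_i)=e^{i\tau Q_i}$. Each $Q_i$ is unitarily equivalent to $H$, so it is positive.

\begin{lemma}\label{lem:basic}
Let $\psi$ be a unit vector.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\psi(Q_i)\le C\psi(H)$ for $1\le i\le m$.
\item $\|U(g)\psi-\psi\|^2\le C|g|\,\psi(H)$ for $|g|\le\rho$.
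\item $J$ commutes with $e^{-tH}$, and $T_t(a)\to\omega(a)1$ weakly as $t\to\infty$, for every $a\in M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The convex cone generated by the orbit of $X_0$ is invariant and has nonempty interior. Average an interior point over the adjoint action of $SO(2)\times SO(d)$. The result is an interior point in the fixed space $\R X_0$. Adding a large multiple of $X_0$ shows that $X_0$ is itself interior. Hence $CX_0-X_i$ is a nonnegative combination of points of the orbit for some $C$, and $CH-Q_i\ge0$ on smooth vectors. These form a core for $H^{1/2}$.

(b) Write $g$ as a product as in Section~\ref{ssec:group}. Then
\[
 \|U(g)\psi-\psi\|\le\sum_i\|(e^{i\tau_iQ_i}-1)\psi\|.
\]
Now use $|e^{ix}-1|^2\le2|x|$ and (a).

(c) The first assertion follows from \eqref{eq:BDL} and $J\Delta^{1/4}a\Omega=\Delta^{1/4}a^*\Omega$. For $b,b'\in M'$ we have
\[
 \langle b\Omega,T_t(a)b'\Omega\rangle
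 =\langle\Delta^{-1/4}b'^*b\Omega,e^{-tH}\Delta^{1/4}a\Omega\rangle
 \longrightarrow\langle b\Omega,b'\Omega\rangle\,\omega(a),
\]
because $\ker H=\C\Omega$. Since $M'\Omega$ is dense, this proves the second assertion.
\end{proof}

\subsection{Noncommutative \texorpdfstring{$L^p$}{Lp} spaces}\label{ssec:Lp}

Embed $L^\infty=M$ in the predual $L^1$ of $M'$ by $a\mapsto\omega(a\,\cdot\,)$, so that
\begin{equation}\label{eq:L1}
 \|a\|_1=\sup\{|\omega(ab')|:b'\in M',\ \|b'\|\le1\}.
\end{equation}
Let $L^p=[L^\infty,L^1]_{1/p}$ be the complex interpolation space. After identifying $M'$ with $M$ by $b'\mapsto Jb'^*J$, these are the symmetrically embedded $L^p$ spaces of Kosaki and Terp \cite{Kos84,Ter82}. We need the following properties.
\begin{itemize}
\item $M$ is dense in each $L^p$, and $L^q$ embeds contractively in $L^p$ for $q\ge p$.
\item $[L^{p_0},L^{p_1}]_\eta=L^p$ isometrically, where $1/p=(1-\eta)/p_0+\eta/p_1$.
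\item $\|a\|_2=\|\Delta^{1/4}a\Omega\|$.
\item For $1<p<\infty$ and $1/p+1/p'=1$, the bilinear form $(a,b)=\langle a^*\Omega,\Delta^{1/2}b\Omega\rangle$ identifies $L^{p'}$ isometrically with the dual of $L^p$.
\end{itemize}
The same definitions apply to $\cA(B)$ for every ball $B$. By multilinear interpolation we mean \cite[Theorem~4.4.1]{BL76}: a multilinear map which is contractive for two choices of endpoint spaces is contractive on the complex interpolation spaces between them.

\subsection{Fields}\label{ssec:fields}

By a \emph{field} we mean a hermitian component of a Wightman field on Minkowski space, acting on $\cH$. All fields have a common invariant domain $\cD\ni\Omega$, stable under the translations and dilations in $U(\Gamma)$. A field $\phi$ has \emph{scaling dimension} $h$ if $\alpha_g(\phi(x))=r^h\phi(y+rx)$ for $g(x)=y+rx$, $r>0$. It is \emph{associated} with $\cA$ if, for every real test function $f$ supported in $O_0$, the operator $\phi(f)$ has a closed symmetric extension affiliated with $M$; compare \cite{DSW86}. Wightman functions are real analytic near configurations of distinct points at time zero \cite{Jos65}.

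A \emph{scalar primary} is a field that transforms under $U$ as a conformal density of weight $h$, along every conformal flow that keeps the support of the test function inside Minkowski space. A family $(\phi_i)$ of scalar primaries is \emph{orthonormal} if
\[
 \langle\Omega,\phi_i(x)\phi_j(y)\Omega\rangle=\delta_{ij}|x-y|^{-2h_i}
\]
at spacelike separation.

A \emph{stress tensor} is a conserved, symmetric, traceless primary field of rank two and scaling dimension $d$ which satisfies the Ward identities for $U$. We use three standard facts about it; see \cite{OP94}, and \cite{DKKPS18} for the additional parity-odd structure in $d=3$. Its two-point distribution is $C_T$ times a distribution that depends only on $d$. Its three-point function at mutually spacelike points lies in a finite-dimensional space $V_d$ that depends only on $d$, and the elements of $V_d$ are determined by their values near any one configuration. Finally, the Ward identities express $C_T$ as the value of a fixed linear functional on $V_d$ at that three-point function.

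\section{Logarithms of slowly varying operators}\label{sec:slow}

This section concerns positive operators whose derivative along a flow is dominated by the operator itself. We show that conjugation by a power of such an operator changes the generator by a linear term and a small remainder. We then construct such operators by smoothing.

\subsection{Conjugation of a generator}\label{ssec:conjugation}

Let $Q$ be self-adjoint. Call a bounded operator $a$ \emph{$Q$-differentiable} if $\tau\mapsto e^{i\tau Q}ae^{-i\tau Q}$ is differentiable in norm, and let $\delta a$ be its derivative at $0$. Such an operator preserves $\dom Q$, and $\delta a=i[Q,a]$ there. The $Q$-differentiable operators form an algebra which is stable under holomorphic functional calculus.

\begin{definition}\label{def:slow}
Let $\kappa>0$. A bounded positive invertible operator $G$ is \emph{$(Q,\kappa)$-slow} if it is $Q$-differentiable and $-\kappa G\le\delta G\le\kappa G$.
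\end{definition}

\begin{lemma}[conjugation estimate]\label{lem:conjugation}
There is an absolute constant $c_0$ with the following property. Let $G$ be $(Q,\kappa)$-slow and put $F=\log G$. For $|\re z|\le1/4$ we have, on $\dom Q$,
\begin{equation}\label{eq:conjugation}
 e^{zF}Qe^{-zF}=Q+iz\,\delta F+R(z),\qquad\|R(z)\|\le c_0\kappa|z|^2.
\end{equation}
The operators $\delta F$ and $R(z)$ lie in the von Neumann algebra generated by $G$ and $\delta G$.
\end{lemma}

\begin{proof}
Consider the entire functions $Y(w)=e^{wF}(\delta F)e^{-wF}$ and $Z(z)=\int_0^zY(w)\,\dd w$. Duhamel's formula
\[
 \delta(e^{zF})=z\int_0^1e^{uzF}(\delta F)e^{(1-u)zF}\,\dd u
\]
gives $e^{zF}Qe^{-zF}=Q+iZ(z)$ on $\dom Q$. It also gives
\[
 W:=G^{-1/2}(\delta G)G^{-1/2}=Z(\tfrac12)-Z(-\tfrac12).
\]
By hypothesis, $\|W\|\le\kappa$. Conjugating the last identity by $G^{i\tau}$, we obtain
\[
 Z(\tfrac12+i\tau)-Z(-\tfrac12+i\tau)=G^{i\tau}WG^{-i\tau}\qquad(\tau\in\R).
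\]

On the strip $|\re\zeta|\le1/2$ the function $Y$ is bounded, so $Z$ grows at most linearly. For $|\re w|<1/2$, integrate $\pi^2Z(\zeta)/\sin^2\pi(\zeta-w)$ around the boundary of the strip. The only pole is at $w$, with residue $Y(w)$. Since $\sin^2\pi\zeta$ has period $1$, this yields
\begin{equation}\label{eq:Y}
 Y(w)=\frac\pi2\int_\R\frac{G^{i\tau}WG^{-i\tau}}{\cos^2\pi(i\tau-w)}\,\dd\tau.
\end{equation}
In particular, $Y(w)$ lies in the stated algebra. The $w$-derivative of the scalar kernel is bounded in $L^1(\R)$, uniformly for $|\re w|\le1/4$. Hence $\|Y'(w)\|\le2c_0\kappa$ on that strip, for an absolute constant $c_0$. Taylor's formula for $R(z)=i(Z(z)-zY(0))$ gives \eqref{eq:conjugation}.
\end{proof}

At $w=0$, formula \eqref{eq:Y} is a known expression for the derivative of the logarithm; see \cite{SBT17}.

\begin{lemma}[summation over commuting algebras]\label{lem:passivity}
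Let $Q\ge0$, and let $G_1,\dots,G_N$ be $(Q,\kappa)$-slow. Suppose that the von Neumann algebras generated by the pairs $\{G_j,\delta G_j\}$ commute with one another. Then every unit vector $\psi$ satisfies
\[
 \sum_{j=1}^N\psi(\delta\log G_j)^2\le4c_0\kappa\,\psi(Q).
\]
\end{lemma}

\begin{proof}
Put $F_j=\log G_j$ and $v=\prod_je^{i\lambda_jF_j}$, with $\lambda_j\in\R$. The bounded terms in \eqref{eq:conjugation} for $F_j$ commute with $F_k$ when $k\ne j$. Conjugating by one factor at a time, we find
\[
 0\le v^*Qv=Q+\sum_j\bigl(\lambda_j\,\delta F_j+R_j(-i\lambda_j)\bigr).
\]
This inequality extends from $\dom Q$ to the form domain of $Q$. Therefore
\[
 0\le\psi(Q)+\sum_j\bigl(\lambda_j\psi(\delta F_j)+c_0\kappa\lambda_j^2\bigr).
\]
Take $\lambda_j=-\psi(\delta F_j)/(2c_0\kappa)$.
\end{proof}

\subsection{Smoothing}\label{ssec:smoothing}

Let $L$ be either $\Gamma$, or the group $\R$ with its usual metric acting by the time translations $e^{i\tau H}$. For $X$ in the Lie algebra of $L$, let $\delta_X$ be the derivative of $\alpha_{\exp\tau X}$ at $\tau=0$. For $s\ge2$, define a probability density on $L$, with respect to left Haar measure, by
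\[
 w_s(g)=z_s^{-1}\bigl(e^{-s|g|/\rho}-e^{-s}\bigr)_+.
\]
Let $V$ be the volume of $\{|g|<\rho\}$ and put $\nu_s=V/z_s$. The expression in parentheses is at most $1$, and it is at least $e^{-1}-e^{-2}$ when $|g|\le\rho/s$. Hence $cs^{-\dim L}\le z_s\le V$. It follows that
\begin{equation}\label{eq:weights}
\begin{gathered}
 1\le\nu_s\le Cs^{\dim L},\qquad\int_Lw_s(g)|g|^{1/2}\,\dd g\le Cs^{-1/2},\\
 w_s(g)\ge c\quad\text{for }|g|\le\rho/s.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:smoothing}
Let $P$ be an operator with $0\le P\le e^s$, and put
\[
 G=\int_Lw_s(g)\alpha_g(P)\,\dd g+\nu_s1.
\]
Then $G$ is differentiable in norm along every one-parameter subgroup of $L$, the derivative $\delta_XG$ is linear in $X$, and
\[
 \pm\delta_XG\le\frac s\rho\,|X|\,G.
\]
Both $G$ and $\delta_XG$ lie in the von Neumann algebra generated by the $\alpha_g(P)$ with $|g|\le\rho$.
\end{lemma}

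\begin{proof}
The density $w_s$ is Lipschitz and compactly supported, so its left translates are differentiable in $L^1(L)$. Thus $\delta_XG=-\int(Xw_s)(g)\alpha_g(P)\,\dd g$, where $Xw_s$ is the derivative along $\tau\mapsto\exp(\tau X)g$. The metric is right-invariant, so almost everywhere
\[
 |Xw_s|\le\frac s\rho\,|X|\bigl(w_s+z_s^{-1}e^{-s}1_{\{|g|<\rho\}}\bigr).
\]
Integrate this against $\alpha_g(P)\ge0$, and use $P\le e^s$ in the second term.
\end{proof}

\section{An energy bound for local observables}\label{sec:energy}

We now show that a local observable whose large values are rare in the vacuum can have a large mean only in states of high energy. This is where locality and the condition $d\ge3$ enter. The statement is of the same nature as the Bekenstein-type bound of Longo \cite{Lon24}, which concerns states localized in the given region.

\subsection{Statement and reduction to slow operators}\label{ssec:energy-statement}

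\begin{proposition}[energy bound]\label{prop:energy}
Let $s\ge2$, and let $F\in\cA(O_{-1})$ satisfy $0\le F\le s$. For every unit vector $\psi$,
\[
 \psi(F)\le\log\omega(e^F)+C\log s+C\sqrt{s\,\psi(H)}.
\]
\end{proposition}

This follows from the next estimate, which is proved in Section~\ref{ssec:transport-proof}.

\begin{proposition}[contraction to a point]\label{prop:transport}
Let $G\in\cA(O_{-2})$ be positive and invertible. Suppose that the norm derivatives $\delta_XG$ exist for all $X\in\fg$, are linear in $X$, belong to $\cA(O_{-2})$, and satisfy $\pm\delta_XG\le\kappa|X|G$. Then, for every unit vector $\psi$,
\[
 |\psi(\log G)-\omega(\log G)|\le C\sqrt{\kappa\,\psi(H)}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
We may assume that $E=\psi(H)$ is finite. Apply Lemma~\ref{lem:smoothing} with $L=\Gamma$ and $P=e^F$. By the choice of $\rho$, the resulting operator $G$ satisfies the hypotheses of Proposition~\ref{prop:transport} with $\kappa=s/\rho$. Since $\omega$ is invariant and $\omega(e^F)\ge1$, Jensen's inequality gives
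\[
 \omega(\log G)\le\log\bigl(\omega(e^F)+\nu_s\bigr)\le\log\omega(e^F)+C\log s.
\]

The logarithm is operator monotone and operator concave, so
\[
 \log G\ge\int_\Gamma w_s(g)\alpha_g(F)\,\dd g.
\]
By Lemma~\ref{lem:basic}(b),
\[
 |\psi(\alpha_g(F))-\psi(F)|\le2s\|U(g)\psi-\psi\|\le Cs\sqrt{|g|E}\qquad(|g|\le\rho).
\]
With \eqref{eq:weights}, these inequalities give $\psi(\log G)\ge\psi(F)-C\sqrt{sE}$. Proposition~\ref{prop:transport} completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:transport}}\label{ssec:transport-proof}

\begin{proof}
Assume that $E=\psi(H)$ is finite, and define
\[
 u(g)=\psi(\alpha_g(\log G))\qquad(g\in\Gamma).
\]
This is a real $C^1$ function. Its derivative along $\tau\mapsto\exp(\tau X)g$ is
\[
 (Xu)(g)=\psi\bigl(\delta_X\log\alpha_g(G)\bigr).
\]
We have $\delta_X\alpha_g(G)=\alpha_g(\delta_{\Ad(g^{-1})X}G)$. So, by \eqref{eq:Ad}, for $k\in K$ and $t\ge0$ the operator $\alpha_{k\Lambda_t}(G)$ is $(Q_i,C\kappa e^t)$-slow for each $i$. It lies in $\cA(kO_{t-2})$, and so do its derivatives.

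\emph{Rotations.}
Apply Lemma~\ref{lem:passivity} with $N=1$ and $t=0$, and then Lemma~\ref{lem:basic}(a). This gives $|(X_iu)(k)|\le C\sqrt{\kappa E}$ for all $k\in K$. As $K$ is compact and connected,
\begin{equation}\label{eq:rotations}
 \Bigl|u(1)-\int_Ku(k)\,\dd k\Bigr|\le C\sqrt{\kappa E},
\end{equation}
where $\dd k$ is the Haar probability measure.

\emph{Dilations.}
Fix $t\ge0$. The base of $O_{t-2}$ is a ball in $S^n$ of radius at most $Ce^{-t}$. Hence there are $k_1,\dots,k_N\in K$, with $N\ge ce^{nt}$, such that the diamonds $k_jO_{t-2}$ have disjoint bases. The same holds for the diamonds $kk_jO_{t-2}$, for any $k\in K$. By locality, Lemma~\ref{lem:passivity} applies and gives
\[
 \sum_{j=1}^N|(X_iu)(kk_j\Lambda_t)|^2\le C\kappa e^tE.
\]
Integrating over $k$ and dividing by $N$, we obtain
\begin{equation}\label{eq:gradient}
 \int_K|(X_iu)(k\Lambda_t)|^2\,\dd k\le C\kappa E\,e^{-(n-1)t}\qquad(1\le i\le m).
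\end{equation}
Now $\partial_t\,u(k\Lambda_t)=((\Ad(k)D)u)(k\Lambda_t)$, and the coefficients of $\Ad(k)D$ in the basis $X_1,\dots,X_m$ are bounded on $K$. So \eqref{eq:gradient} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:dilations}
 \Bigl|\frac{\dd}{\dd t}\int_Ku(k\Lambda_t)\,\dd k\Bigr|\le C\sqrt{\kappa E}\,e^{-(n-1)t/2}.
\end{equation}

\emph{The limit.}
The right side of \eqref{eq:dilations} is integrable over $t\ge0$, because $n\ge2$. Since $T_2(\log G)\in M$, Lemma~\ref{lem:basic}(c) shows that $u(k\Lambda_t)\to\omega(\log G)$ for each $k$ as $t\to\infty$. The function $u$ is bounded, so its averages over $K$ have the same limit. Integrate \eqref{eq:dilations} and add \eqref{eq:rotations}.
\end{proof}

\section{A H\"older estimate for local operators}\label{sec:Holder}

Proposition~\ref{prop:energy} controls the mean of a local observable. In this section we control its exponential moments on the range of $e^{-tH}$, and obtain \eqref{eq:intro-Holder}.

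\begin{theorem}\label{thm:Holder}
There is $\theta\in(0,1)$, depending only on $d$, such that
\[
 \|ae^{-2H}\|\le\|a\|^{1-\theta}\|a\Omega\|^\theta\qquad(a\in M).
\]
\end{theorem}

\begin{proof}
It is enough to prove the inequality with an extra factor $C$ on the right. Indeed, we can then apply it to $a^{\otimes N}$ in the $N$-th tensor power of the net, take $N$-th roots, and let $N\to\infty$.

Normalize $\|a\|=1$. As $\Omega$ is separating, we can write $\|a\Omega\|^2=e^{-s}$ with $0\le s<\infty$. Because of the factor $C$, we may assume that $s$ exceeds any fixed constant depending on $d$.

\emph{The weight.}
Apply Lemma~\ref{lem:smoothing} with $L=\R$ and $P=e^sa^*a$. We obtain an $(H,s/\rho)$-slow operator
\begin{equation}\label{eq:G}
 G=e^s\int_\R w_s(\tau)\,e^{i\tau H}a^*a\,e^{-i\tau H}\,\dd\tau+\nu_s1\in\cA(O_{-1}).
\end{equation}
It satisfies $1\le G\le2e^s$ and $\omega(G)=1+\nu_s\le Cs$. Put $F=\log G$, so that $0\le F\le2s$. Proposition~\ref{prop:energy} gives $\psi(F)\le C\log s+C\sqrt{s\,\psi(H)}$ for all unit vectors $\psi$. Consequently, for every $\mu>0$,
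\begin{equation}\label{eq:form}
 2\mu F\le H+C\mu\log s+C\mu^2s
\end{equation}
as quadratic forms.

\emph{The weighted semigroup.}
Let $0<\mu\le1/8$, and let $\chi\in\dom H$ be a unit vector. For $0\le t\le2$, put
\[
 \psi_t=e^{-tH}\chi,\qquad\varphi_t=e^{\mu tF}\psi_t\in\dom H.
\]
Lemma~\ref{lem:conjugation} with $z=\mu t$ gives
\[
 \frac{\dd}{\dd t}\varphi_t=\bigl(\mu F-H-i\mu t\,\delta F-R(\mu t)\bigr)\varphi_t,
 \qquad\|R(\mu t)\|\le C\mu^2s.
\]
The operator $\delta F$ is self-adjoint, so it does not contribute to the derivative of the norm. By \eqref{eq:form},
\[
 \frac{\dd}{\dd t}\|\varphi_t\|^2\le2\mu\langle\psi_t,(b-F)e^{2\mu tF}\psi_t\rangle,
 \qquad b=C_1(\log s+\mu s),
\]
where $C_1\ge1$ depends only on $d$. For $x\ge0$ we have $(b-x)e^{2\mu tx}\le be^{4\mu b}$. Since $\|\psi_t\|\le1$, it follows that
\[
 \|\varphi_t\|^2\le1+4\mu b\,e^{4\mu b}\le e^{8\mu b}.
\]
From now on $\mu=1/(8C_1)$. The last estimate becomes
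\[
 \langle\psi_t,G^{2\mu t}\psi_t\rangle\le s\,e^{\mu s}\qquad(0\le t\le2).
\]
Moreover, $G\le(2e^s)^{1-2\mu t}G^{2\mu t}$. Therefore
\begin{equation}\label{eq:smoothed}
 e^{-s}\langle\psi_t,G\psi_t\rangle\le2s\,e^{-\mu s}\qquad(1\le t\le2).
\end{equation}

\emph{Removal of the smoothing.}
The function $v(z)=\|ae^{-zH}\chi\|^2$ is subharmonic for $\re z>0$. By \eqref{eq:G}, \eqref{eq:smoothed} and the lower bound for $w_s$ in \eqref{eq:weights},
\[
 \int_{-\rho/s}^{\rho/s}v(t+i\tau)\,\dd\tau\le Cs\,e^{-\mu s}\qquad(1\le t\le2).
\]
The mean value inequality on the disc of radius $\rho/s$ about $3/2$ gives
\[
 v(3/2)\le Cs^2e^{-\mu s}\le Ce^{-\mu s/2}.
\]
Taking the supremum over $\chi$, we get $\|ae^{-2H}\|\le\|ae^{-3H/2}\|\le C\|a\Omega\|^{\mu/2}$. This proves the theorem with $\theta=\mu/2$.
\end{proof}

\section{Hypercontractivity}\label{sec:hyper}

By duality, Theorem~\ref{thm:Holder} says that vectors in the range of $e^{-2H}$ can be approximated, at a polynomial rate, by local operators acting on the vacuum. We put this in a form adapted to the $L^p$ spaces and then prove Theorem~\ref{thm:hyper}.

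\subsection{Approximation by local operators}\label{ssec:approximation}

\begin{lemma}\label{lem:approximation}
Let $\xi=e^{-2H}\chi$ with $\|\chi\|\le1$. For every $\lambda\ge1$ there is $b\in M$ such that
\[
 \|b\|\le\lambda,\qquad\|\xi-\Delta^{1/4}b\Omega\|\le2\lambda^{-\theta}.
\]
\end{lemma}

\begin{proof}
Let $\sigma$ be the positive part of the hermitian normal functional $\langle\xi,\,\cdot\,\xi\rangle-\lambda^2\omega$ on $M$, and let $p$ be its support projection. By Theorem~\ref{thm:Holder},
\[
 \|\sigma\|=\|p\xi\|^2-\lambda^2\omega(p)\le\omega(p)^\theta-\lambda^2\omega(p).
\]
The right side is nonnegative only if $\omega(p)\le\lambda^{-2}$. Hence $\|\sigma\|\le\lambda^{-2\theta}$.

Since $M$ has a separating vector, $\sigma=\langle\zeta,\,\cdot\,\zeta\rangle$ for some $\zeta\in\cH$, and $\|\zeta\|\le\lambda^{-\theta}$. For all $a\in M$ we have $\|a\xi\|^2\le\lambda^2\|a\Omega\|^2+\|a\zeta\|^2$. So the map $(\lambda a\Omega,a\zeta)\mapsto a\xi$, extended by zero on the orthogonal complement of its domain, is a contraction $\cH\oplus\cH\to\cH$ that intertwines the actions of $M$. Its two components are contractions in $M'$. This gives $b'\in M'$ with
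\begin{equation}\label{eq:commutant}
 \|b'\|\le\lambda,\qquad\|\xi-b'\Omega\|\le\lambda^{-\theta}.
\end{equation}
We have $b'\Omega=\Delta^{1/2}b_2\Omega$, where $b_2=Jb'^*J\in M$. By Lemma~\ref{lem:basic}(c), the argument for \eqref{eq:commutant} also applies to $J\xi=e^{-2H}J\chi$. Conjugating the result by $J$ gives $b_1\in M$ with $\|b_1\|\le\lambda$ and $\|\xi-b_1\Omega\|\le\lambda^{-\theta}$.

The function $1/(2\cosh(x/4))$ is the Fourier transform of a positive measure $\beta$ of mass $1/2$. Put
\[
 b=\int_\R\Delta^{i\tau}(b_1+b_2)\Delta^{-i\tau}\,\dd\beta(\tau)\in M.
\]
Then $\|b\|\le\lambda$ and $b\Omega=\Delta^{1/4}(1+\Delta^{1/2})^{-1}(b_1+b_2)\Omega$. With $\Pi=\Delta^{1/2}(1+\Delta^{1/2})^{-1}$, we obtain
\[
 \xi-\Delta^{1/4}b\Omega=\Pi(\xi-b_1\Omega)+(1-\Pi)(\xi-\Delta^{1/2}b_2\Omega).
\]
As $0\le\Pi\le1$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hyper}}\label{ssec:hyper-proof}

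\begin{proof}
Put $r=2+\theta$, and let $a\in M$ satisfy $\|a\|_2\le1$. Apply Lemma~\ref{lem:approximation} with $\chi=\Delta^{1/4}a\Omega$ and $\lambda=2^j$. By \eqref{eq:BDL}, we obtain $b_j\in M$, $j\ge0$, with
\[
 \|b_j\|\le2^j,\qquad\|T_2a-b_j\|_2\le2\cdot2^{-j\theta}.
\]
The interpolation inequality $\|x\|_r\le\|x\|_2^{2/r}\|x\|^{1-2/r}$ gives
\[
 \|b_{j+1}-b_j\|_r\le4\cdot2^{-2j\theta/r}\,2^{j\theta/r}=4\cdot2^{-j\theta/r}.
\]
So $(b_j)$ converges in $L^r$ to an element of norm at most $C$. Since $L^r$ embeds in $L^2$, this element is $T_2a$. We have shown that $\|T_2a\|_r\le C\|a\|_2$ for all $a\in M$.

To remove the constant, let $b\in M$. In the $N$-th tensor power of the net, multilinear interpolation between $L^1$ and $L^\infty$ gives $\|b^{\otimes N}\|_{r'}\le\|b\|_{r'}^N$. Therefore
\[
 |(T_2a,b)|^N=|(T_2(a^{\otimes N}),b^{\otimes N})|\le C\|a\|_2^N\|b\|_{r'}^N.
\]
Take $N$-th roots and let $N\to\infty$. By duality, $T_2:L^2\to L^r$ is a contraction.

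Each $T_t$, $t\ge0$, is a contraction on $L^\infty$, and on $L^2$ by \eqref{eq:BDL}. By interpolation, for all $p\ge2$ the maps $T_t:L^p\to L^p$ and $T_2:L^p\to L^{pr/2}$ are contractions. Hence $T_t:L^2\to L^q$ is a contraction as soon as
\[
 t\ge2\Bigl\lceil\frac{\log(q/2)}{\log(r/2)}\Bigr\rceil.
\]
Since $r/2\le2$, the right side is at most $\gamma\log q$ with $\gamma=2/\log(r/2)$.
\end{proof}

\section{Operator product coefficients}\label{sec:OPE}

Theorem~\ref{thm:multilinear} is now proved. It remains to pass from bounded observables to fields.

\subsection{Correlation functions}\label{ssec:correlators}

Let $x_1,\dots,x_N\in\R^n$ be distinct points at time zero, $N\ge2$. Put
\[
 r_i=\tfrac12N^{-\gamma}\min_{j\ne i}|x_i-x_j|,\qquad g_i(x)=x_i+r_ix.
\]
The balls with centres $x_i$ and radii $N^\gamma r_i$ are disjoint. By Theorem~\ref{thm:multilinear}, the formula
\begin{equation}\label{eq:Phi}
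 \Phi(\Delta^{1/4}a_1\Omega,\dots,\Delta^{1/4}a_N\Omega)
 =\omega\bigl(\alpha_{g_1}(a_1)\cdots\alpha_{g_N}(a_N)\bigr)\qquad(a_i\in M)
\end{equation}
extends to a multilinear form $\Phi$ on $\cH^N$ of norm at most $1$.

\begin{lemma}\label{lem:fields}
Let $\phi_1,\dots,\phi_N$ be fields associated with $\cA$, of scaling dimensions $h_i$, and let $f_1,\dots,f_N$ be real test functions supported in $O_0$. Then the vectors $v_i=\Delta^{1/4}\phi_i(f_i)\Omega$ are defined, $\|v_i\|\le\|\phi_i(f_i)\Omega\|$, and
\[
 \Phi(v_1,\dots,v_N)=\int\langle\Omega,\phi_1(g_1y_1)\cdots\phi_N(g_Ny_N)\Omega\rangle\prod_ir_i^{h_i}f_i(y_i)\,\dd y_i.
\]
\end{lemma}

\begin{proof}
Let $S_i$ be a closed symmetric extension of $\phi_i(f_i)$ affiliated with $M$, and put $a_{i,l}=S_i1_{[0,l]}(|S_i|)\in M$. As $l\to\infty$, both $a_{i,l}$ and $a_{i,l}^*$ converge to $\phi_i(f_i)$ strongly on $\cD$. Hence $a_{i,l}\Omega\to\phi_i(f_i)\Omega$ and
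\[
 \Delta^{1/2}a_{i,l}\Omega=Ja_{i,l}^*\Omega\longrightarrow J\phi_i(f_i)\Omega.
\]
The inequality $\|\Delta^{1/4}\eta\|^2\le\|\eta\|\,\|\Delta^{1/2}\eta\|$ now shows that $\Delta^{1/4}a_{i,l}\Omega\to v_i$, and it gives the bound on $\|v_i\|$. Substitute $a_i=a_{i,l_i}$ in \eqref{eq:Phi} and let $l_N,l_{N-1},\dots,l_1$ tend to infinity, in that order. At each step the operator in question acts on a fixed vector of $\cD$, so the limit is the stated correlation function.
\end{proof}

Fix a nonnegative test function $f$ of integral $1$ supported in $O_0$, and put $f_\epsilon(x)=\epsilon^{-d}f(x/\epsilon)$ for $0<\epsilon\le1$. For a field $\phi$ associated with $\cA$, define its \emph{radial norm} by
\[
 |\phi|=\liminf_{\epsilon\to0}\|\Delta^{1/4}\phi(f_\epsilon)\Omega\|.
\]
This is the modular expression for the norm of $\phi(0)\Omega$ in radial quantization.

\begin{proposition}[fields of arbitrary spin]\label{prop:points}
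Let $\phi_1,\dots,\phi_N$ be fields associated with $\cA$, of scaling dimensions $h_i$ and finite radial norms. At distinct points at time zero,
\[
 |\langle\Omega,\phi_1(x_1)\cdots\phi_N(x_N)\Omega\rangle|
 \le\prod_{i=1}^N\Bigl(\frac{2N^\gamma}{\min_{j\ne i}|x_i-x_j|}\Bigr)^{h_i}|\phi_i|.
\]
\end{proposition}

\begin{proof}
In Lemma~\ref{lem:fields} take $f_i=f_{\epsilon_i}$, and let each $\epsilon_i\to0$ along a sequence realizing $|\phi_i|$. The Wightman function is continuous near $(x_1,\dots,x_N)$, and $\Phi$ has norm at most $1$.
\end{proof}

\begin{lemma}[normalization]\label{lem:normalization}
Let $(\phi_i)$ be an orthonormal family of scalar primaries associated with $\cA$. For each $\epsilon$, the vectors $v_i(\epsilon)=\Delta^{1/4}\phi_i(f_\epsilon)\Omega$ are pairwise orthogonal. Their norms tend to $1$ as $\epsilon\to0$.
\end{lemma}

\begin{proof}
Introduce coordinates on $O_0$ by
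\[
 x^0=\frac{\sinh\tau}{e(x)},\qquad|\mathbf x|=\frac{\sinh u}{e(x)},\qquad e(x)=\cosh u+\cosh\tau.
\]
They identify $O_0$ conformally with the product of $\R$ and $n$-dimensional hyperbolic space, with $u$ the hyperbolic distance from the origin. If $\ell$ is the hyperbolic distance between the spatial components of $x$ and $x'$, then
\[
 |\mathbf x-\mathbf x'|^2-(x^0-x'^0)^2=\frac{2\cosh\ell-2\cosh(\tau-\tau')}{e(x)e(x')}.
\]
The modular group acts on the fields $e^{-h_i}\phi_i$ by translating $\tau$ at speed $2\pi$. Continuing the two-point function analytically to the imaginary shift $\pi$, we get
\[
 \langle v_i(\epsilon),v_j(\epsilon)\rangle
 =\delta_{ij}\iint f_\epsilon(x)f_\epsilon(x')
 \Bigl(\frac{e(x)e(x')}{2\cosh\ell+2\cosh(\tau-\tau')}\Bigr)^{h_i}\dd x\,\dd x'.
\]
The kernel is continuous and equals $1$ at $x=x'=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:OPE}}\label{ssec:OPE-proof}

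\begin{proof}
Since $n\ge2$, we can take $x_1,x_2,x_3\in\R^n$ to be the vertices of an equilateral triangle of side $1$. Then $r_1=r_2=r_3=r$, where $r=3^{-\gamma}/2$.

(i) By Lemma~\ref{lem:fields},
\[
 \lim_{\epsilon\to0}\Phi\bigl(v_i(\epsilon),v_j(\epsilon),v_k(\epsilon)\bigr)=r^{h_i+h_j+h_k}C_{ijk}.
\]
The linear functional $\Phi(v_i(\epsilon),v_j(\epsilon),\,\cdot\,)$ has norm at most $\|v_i(\epsilon)\|\,\|v_j(\epsilon)\|$. Apply Bessel's inequality to finitely many of the orthogonal vectors $v_k(\epsilon)$, and let $\epsilon\to0$. By Lemma~\ref{lem:normalization},
\[
 \sum_kr^{2(h_i+h_j+h_k)}|C_{ijk}|^2\le1
\]
for every finite set of indices $k$. Scaling dimensions are nonnegative, so (i) holds for every $A\ge1/r$.

(ii) Let $W\in V_d$ be the three-point function of the stress tensor. Smearing three components with real test functions supported in $g_1O_0$, $g_2O_0$ and $g_3O_0$ defines a linear functional on $V_d$. These functionals separate the points of $V_d$. Choose finitely many of them, $\ell_1,\dots,\ell_p$, that span its dual; this choice depends only on $d$. By Lemma~\ref{lem:fields} and the form of the two-point function, $|\ell_j(W)|\le C\,C_T^{3/2}$ for each $j$. By the Ward identities, $C_T$ is a fixed linear combination of the numbers $\ell_j(W)$. Thus $C_T\le C\,C_T^{3/2}$, and so $C_T\ge C^{-2}$. Enlarging $A$ if necessary completes the proof.
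\end{proof}

\begin{remark}[sharpness]\label{rem:sharp}
Let $\varphi$ be a normalized generalized free scalar field of scaling dimension $\eta$. The Wick power $\phi={:}\varphi^{2l}{:}/\sqrt{(2l)!}$ is a normalized scalar primary of scaling dimension $2l\eta$, and Wick's theorem gives
\[
 C_{\phi\phi\phi}=\binom{2l}{l}^{3/2}.
\]
For $d\ge3$, take $\eta=(d-2)/2$ and let $l\to\infty$. This shows that exponential growth occurs and that $A\ge2^{1/(d-2)}$. For $d=2$, covariance under the universal cover of $SO_0(2,2)$ allows every $\eta>0$. The choice $\eta=1/(2l)$ gives fields of scaling dimension $1$ with unbounded coefficients, so Theorem~\ref{thm:OPE}(i) fails in that dimension.
\end{remark}

\end{document}
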